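# REDUCTIONS OF CRYSTALLINE REPRESENTATIONS OF ARBITRARY DIMENSION AND BOUNDED SLOPE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K/\mathbb Q_p$ be unramified. We compute the semisimplified mod $p$ reduction of every $n$-dimensional crystalline representation of $G_K$ of slope at most $S$ and generic weight. The weights are unbounded, the excluded weights have density $O(1/p)$, and the Hodge filtration is arbitrary. For $K=\mathbb Q_p$ and generic filtrations, the answer is given by Meinrenken's tiling for the affine Weyl group. We deduce a version of the Breuil–Buzzard–Emerton conjecture in all dimensions, for generic weights.

## 1. Introduction

Let $p$ be a prime and let $K$ be the unramified extension of $\mathbb Q_p$ of degree $f$. We compute mod $p$ reductions of crystalline representations of $G_K$ in every dimension.

Most work on this problem concerns the two-dimensional representations $V_{k,a_p}$ of $G_{\mathbb Q_p}$. Small weights are treated in [Bre03] and large slopes in [BLZ04, BL22]. Bounded slopes have been studied one range at a time: $(0,1)$ in [BG09], slope $1$ in [BGR18], and slope $2$ by Ghate–Majumder [GM26], who propose it as a test case for all integral slopes. Many slopes below $p-1$ are covered by [Ars21, BGV26], and [LTXZ23] determines the slopes giving a very generic reducible reduction.

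These bounded slope results use the $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$. For $f>1$ there are two-dimensional results for large slopes or small weights [Dou10, Guz24a, Guz24b]. In higher dimension, [FL82, LLLM23] require the weights to be small compared with $p$. Bhatt–Gee–Kisin [BGK26] allow all weights, and restrict the list of possible reductions. We know of no earlier determination of the reduction for bounded positive slope and unbounded weights in higher dimension.

We fix some notation. Let $E=\overline{\mathbb Q}_p\supset K$, with $v(p)=1$, maximal ideal $\mathfrak m$ and residue field $\mathbb F$. Put $\pi=-p$. For $\rho\in\mathbb Z_{(p)}$, let $\chi_\rho$ be the character $\tau\mapsto\tau(\pi^\rho)/\pi^\rho \bmod \mathfrak m$ of the inertia group $I_K$. The fundamental characters are $\omega_d=\chi_{1/(p^d-1)}$, and $\omega=\omega_1$.

Let $V$ be crystalline of dimension $n\ge2$ over $E$. Decompose $D=D_{\rm cris}(V^*)=\bigoplus_{i\in\mathbb Z/f}D_i$, where $K$ acts on $D_0$ by the inclusion and $\varphi(D_{i-1})=D_i$. After a twist, the filtration on $D_i$ has jumps $k_i=(k_{i,1}\ge\dots\ge k_{i,n}\ge0)$. Let $s=(s_1\ge\dots\ge s_n)$ be the valuations of the eigenvalues of $\varphi^f$. The numbers
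$$S_m=\sum_{a\le m}\Big(\sum_ik_{i,a}-s_a\Big)$$
are nonnegative. We call their maximum the *slope* of $V$. For $V_{k,a_p}$ it is $\min(v(a_p),(k-1)/2)$.

Put
$$\mu_i=\sum_{j\ge1}p^{-j}k_{i+j},\qquad \nu_i=k_i+\mu_i=p\mu_{i-1}.$$
Let $L\ge1$ be least with $p^L>2\max_i k_{i,1}$. The weight is *$N$-generic* if
$$\operatorname{dist}(\nu_{i,a}-\nu_{i,b},\,p^r\mathbb Z)\ge Nr\qquad\text{for all } i,\ a\ne b,\ 1\le r\le L.$$
Raising $k_{i,a}$ by $1$ raises $\nu_{i,a}$ by a number in $(1,2]$. So the non-generic weights have upper density $O_{n,f}(\sum_r Nr/p^r)=O_{n,f}(N/p)$.

Fix an integer $S\ge1$, and put
$$c=2n^2+S,\qquad N=16c.$$
**Throughout, $V$ has slope at most $S$ and $N$-generic weight.** Then $p\ge2N$, and for $a<b$ the number $\mu_{i,a}-\mu_{i,b}$ is positive and at distance at least $N/p$ from $\mathbb Z$. Since $\sum k_i=(1-1/p)\sum\nu_i$, the $s_a$ are distinct. Choose bases $e_{i,a}$ of $D_i$ with $\varphi(e_{i-1,a})=\alpha_{i,a}e_{i,a}$ and $\sum_iv(\alpha_{i,a})=s_a$.

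The reduction is governed by an approximation problem on each $D_i$. Drop the index $i$, put $x=u/\pi$, and let
$$P=\sum_j(1-x)^{-j}\,\mathrm{Fil}^j\otimes E[u^{\pm1}].$$
Let $P^z$ be the set of $y=\sum y_ae_a\in P$ with $\operatorname{ord}_0(y_a)+\mu_a\ge z$ for all $a$, and define $P^{>z}$ likewise. Expand $y=\sum y_{a,j}u^je_a$ at $u=\infty$. For $t\in\mathbb R^n$ set
$$\|y\|_t=\max_{a,j}\big(t_a-v(y_{a,j})\big),\qquad g(t)_b=\min\{\|y\|_t: y\in e_b+P^{>\mu_b}\}.$$
The map $g$ is piecewise affine, and is given by the valuations of finitely many minors.

Call $t\in\mathbb Q^n$ *split* if, for each $b$, some minimizer $Y_b$ has a unique largest term
$$\gamma_b\,u^{-\lambda_b}e_{w(b)}.$$
Then $w$ is a permutation (Lemma 2.4). We define the affine map $\tilde w$ by $\tilde w(y)_{w(b)}=y_b+\lambda_b$.

**Theorem 1.1.**

1. *There are split points $t_i$, for $i\in\mathbb Z/f$, such that*
$$t_i=g_{i-1}(t_{i-1})+v(\alpha_i).\tag{1.1}$$
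2. *For any such points, let $\rho_i\in\mathbb Z_{(p)}^n$ be the solution of $p\rho_{i-1}=\tilde w_i(\rho_i)$. Then*
$$\overline V^{ss}|_{I_K}\cong\bigoplus_a\chi_{\rho_{0,a}}.$$
*The irreducible constituents of $\overline V^{ss}$ correspond to the cycles of $w_1\cdots w_f$.*
3. *Rescale the eigenvectors so that $g_i(t_i)=0$. Then $\overline V^{ss}$ is the tame representation with étale $\varphi$-module*
$$\varphi(y_{i-1,w_i(b)})=\overline{\alpha_{i,w_i(b)}/\gamma_{i,b}}\;u^{\lambda_{i,b}}\,y_{i,b}.\tag{1.2}$$

For generic filtrations we solve (1.1) in closed form. Take $K=\mathbb Q_p$, so that $\mu=k/(p-1)$. Let $\mathcal A$ be the open alcove containing $\mu$, for the hyperplanes $y_a-y_b\in\mathbb Z$. Let $W_{\rm aff}$ be the group generated by the reflections in these hyperplanes. Meinrenken [Mei09, Theorem 1.2], extending Waldspurger [Wal07], proved that the sets
$$(1-\mathbf w)\mathcal A=\{y-\mathbf w(y):y\in\mathcal A\},\qquad\mathbf w\in W_{\rm aff},$$
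partition the hyperplane $\sum y_a=0$.

**Theorem 1.2.** *Let $K=\mathbb Q_p$ and suppose that $S_m\ge n-1$ for $0<m<n$. Suppose that the Hodge filtration is generic in the sense of Section 4. Let $\mathbf w$ be the unique element with $k-s\in(1-\mathbf w)\mathcal A$. Then*
$$\overline V^{ss}|_{I_{\mathbb Q_p}}\cong\bigoplus_a\chi_{\rho_a},\qquad\text{where } p\rho=k+\mathbf w(\rho).$$
*The irreducible constituents correspond to the cycles of the linear part of $\mathbf w$.*

For example, if all the $s_a$ are integers, the answer is $\bigoplus\omega^{s_a}$. For $n=2$ the tiles are the integers and the open intervals between them. This is the dichotomy predicted by Breuil, Buzzard and Emerton: in even weight, a fractional slope should force an irreducible reduction. We obtain a version for every Hodge filtration.

**Corollary 1.3.** *Suppose that, for $0\le i<f$, the filtration on $D_i$ is defined over $E_0\subset E$ in the basis $\varphi^i(e_{0,a})$. If $\overline V^{ss}$ has a constituent of dimension $d$, then the sum of some $d$ of the $s_a$ lies in $v(E_0^\times)$.*

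These results say nothing about small primes or non-generic weights, so they do not contain all of [GM26]. In Section 5 we check agreement where both apply.

The proof has three steps. The maps $g_i$ fold $\mathbb R^n$, and weak admissibility provides a periodic orbit avoiding the folds. The minimizers then solve a Fuchsian differential equation, and the bounds of Dwork–Robba [DR80] control them independently of the size of the weights. Finally, the minimizers are corrected to an étale basis of Kisin's module.

Iterating lattices goes back to Laffaille [Laf80], and a fixed point proof of Meinrenken's theorem appears in [BZ09]. Our averaging over roots of unity is borrowed from [Dwo97]. The final correction is in the spirit of [BL22, LLLM23].

Section 2 contains preliminaries. Theorems 1.1 and 1.2 are proved in Sections 3 and 4.

## 2. Basics

### 2.1. Kisin's modules

Let $K_\infty$ be obtained by adjoining compatible $p$-power roots of $\pi$, and put $\varphi(u)=u^p$. Kisin [Kis06, §1.2] attaches to $D$ vector bundles $\mathcal M_i$ of meromorphic $D_i$-valued functions on the open unit disc. On the region $1/p<v(u)<\infty$, the bundle $\mathcal M_i$ is generated by $P_i$. The Frobenius of $D$ induces maps $\varphi^*\mathcal M_{i-1}\to\mathcal M_i$, which are isomorphisms away from $u=\pi$.

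**Lemma 2.1.** *Suppose that, over a finite coefficient field, the $\mathcal M_i$ have bases on $0<v(u)\le1/2$ with Frobenius matrices $A_i$. Suppose that the $A_i^{\pm1}$ converge on $0\le v(u)\le1/2$ and have integral coefficients. Then $V|_{G_{K_\infty}}$ has a lattice whose reduction corresponds, contravariantly, to the étale $\varphi$-module with matrices $\overline{A}_i$.*

*Proof.* By [Kis06, 1.3.8, 1.3.13, 2.1.5], $\bigoplus\mathcal M_i$ descends to a Breuil–Kisin module whose étale $\varphi$-module gives $V|_{G_{K_\infty}}$. The given bases define a second étale model over the bounded Robba ring. Base change from such models to the Robba ring is fully faithful [Ked05, Theorem 6.3.3]. So the two models agree. ∎

The group $G_{K_\infty}$ surjects onto the tame quotient of $G_K$, so this reduction determines $\overline V^{ss}$. In (1.2), $\varphi$ permutes the vectors $u^{-\rho_{i,b}}y_{i,b}$ up to constants. Hence (1.2) is tame, with inertial characters $\chi_{\rho_{0,a}}$. Each cycle of $w_1\cdots w_f$ gives a direct summand. If the $\rho_{0,a}$ are distinct modulo $\mathbb Z$, these summands are irreducible.

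### 2.2. Useful lemmas

Put $\theta=u\,d/du=x\,d/dx$. The first lemma is a form of the theorem of [DR80].

**Lemma 2.2.** *Let $W\subset E(x)$ be an $E$-subspace of dimension $m\ge1$, and let $h\ge1$. On $W$ we have $\binom\theta h=\sum_{j<m}q_j\theta^j$, where the $q_j\in E(x)$ have Gauss valuation in $x$ at least $-(m-1)\lfloor\log_ph\rfloor$.*

*Proof.* The operators $\partial_h=\frac1{h!}(d/dx)^h=x^{-h}\binom\theta h$ do not decrease the Gauss valuation. Fix $0\ne y_0\in W$, and write $y=y_0z$ for $y\in W$. Then
$$\partial_hy=(\partial_hy_0)z+\sum_{l=1}^hl^{-1}(\partial_{h-l}y_0)\,\partial_{l-1}z'.$$
The derivatives $z'$ form a space of dimension $m-1$, to which we apply induction. Each $y_0z^{(j)}$ is a combination of $y,\dots,\theta^jy$ with coefficients of nonnegative valuation. The factor $l^{-1}$ costs at most $\lfloor\log_ph\rfloor$. ∎

A *folding* is a continuous map $g:\mathbb R^n\to\mathbb R^n$ which, on each piece of a locally finite covering by rational polyhedra, is a permutation of coordinates followed by a rational translation. Foldings are closed under composition. They preserve the coordinatewise order, commute with translation along $(1,\dots,1)$, and do not increase Euclidean distance.

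Write $1_I$ for the indicator vector of $I\subset\{1,\dots,n\}$. At each point $t$ there is a map $\tau$ of indices with
$$g(t-\epsilon1_a)=g(t)-\epsilon1_{\tau(a)}\qquad\text{for small }\epsilon>0.$$
Call $t$ *regular* if $\tau$ is bijective.

**Lemma 2.3.** *A folding with a fixed point has a rational regular fixed point.*

*Proof.* The fixed set $Z$ is convex, because $g$ does not increase Euclidean distance. It is a locally finite union of rational polyhedra, so its relative interior contains a rational point $t$.

Let $I$ be the set of periodic points of $\tau$. We have $g(t-\epsilon1_I)=t-\epsilon1_{I'}$ with $|I'|=|I|$. Monotonicity gives $I'\supset\tau(I)=I$, so $t-\epsilon1_I\in Z$. As $t$ is interior, $t+\epsilon1_I\in Z$, and hence $t-\epsilon1_{I^c}\in Z$. Monotonicity now gives $\tau(I^c)\subset I^c$. Since $I^c$ contains no periodic point, it is empty. ∎

### 2.3. The map $g$

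We drop the index $i$ and put $|k|=\sum k_a$. The next lemma uses only that the jumps are nonnegative and the $\mu_a$ are distinct modulo $\mathbb Z$.

**Lemma 2.4.**

1. *Let $t$ be split. Then $w$ is a permutation, and $t$ determines $w$, $\lambda$ and the $\gamma_b$ modulo $1+\mathfrak m$. Put $\nu'=\tilde w(\mu)$. Then $\nu'_a\ge\mu_a$. There is a unique choice of minimizers $Y_b$ for which every term $u^je_a$ at $\infty$, other than the largest, has $j+\nu'_a<\mu_b$. These form a basis of $P$ with determinant $(1-x)^{-|k|}$.*
2. *The map $g$ is a folding with finitely many pieces. It lowers the sum of the coordinates by $|k|$.*
3. *Every rational regular point is split.*

*Proof.* For $j_0$ large, $P^z$ is the orthogonal sum of $u^{j_0}E[u]^n$ and the finite-dimensional space $W^z$ of elements with all exponents below $j_0$ at $\infty$. Multiplication by $(u-\pi)^{k_1}$ embeds $W^z$ isometrically in the span of finitely many monomials. Now $g(t)_b$ is the distance from $e_b$ to $W^{>\mu_b}$. It is therefore the difference of the logarithmic norms of two Plücker vectors. So $g$ is continuous and piecewise affine, with finitely many rational pieces.

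For rational $t$, rescale so that $t=0$, and let $\overline P^z$ be the reduction of the unit ball of $P^z$. Then $\overline P^{z+1}=u\overline P^z$. This chain jumps exactly on the classes $\mu_b+\mathbb Z$, by one dimension at a time. A nonzero element of $\overline P^{\mu_b}/\overline P^{>\mu_b}$ is obtained by reducing any rescaled minimizer.

Say that $t$ is *graded* if every $\overline P^z$ is the direct sum of its $n$ coordinate parts. This holds in three situations.

* The point $t$ is split. The reduced minimizers, their multiples by powers of $u$, and $u^{j_0}\mathbb F[u]^n$ then span the chain.
* The point $t$ is regular. A minimizer for $b=\tau(a)$ at $t-\epsilon1_a$ is a minimizer at $t$ whose reduction lies in the $a$-th coordinate. The same argument applies.
* The point $t$ avoids a certain finite set of hyperplanes. The reduced Plücker vectors are then eigenvectors of the diagonal torus.

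Suppose that $t$ is graded. Then $\overline P^z$ is spanned by the monomials $u^je_a$ with $j+\nu'_a\ge z$, for a unique $\nu'$. Comparing jumps gives $\nu'_{w(b)}=\mu_b+\lambda_b$, with $w$ a permutation and $\lambda$ integral. Since $e_a\in P^{\mu_a}$, we have $\nu'_a\ge\mu_a$.

Let $\mathcal H^z$ be the $E$-span of these monomials. Truncating the expansion at $\infty$ gives a map
$$\mathrm{pr}_z:P^z\to\mathcal H^z.$$
It reduces to the identity, so it is an isometric isomorphism. Let $Y_b$ be the preimage of $\gamma_bu^{-\lambda_b}e_{w(b)}$ under $\mathrm{pr}_{\mu_b}$, with $\gamma_b$ chosen so that $Y_b\in e_b+P^{>\mu_b}$. This monomial is its unique largest term.

The $u^jY_b$ with $j+\mu_b\ge z$ have triangular images in $\mathcal H^z$, so they form a basis of $P^z$. Their largest terms are distinct monomials, so the basis is orthogonal. Thus $Y_b$ is a minimizer and $t$ is split. Two minimizers differ by an element of $P^{>\mu_b}$, which determines $\gamma_b$ modulo $1+\mathfrak m$.

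The determinant of a basis of $P$ is a monomial times $(1-x)^{-|k|}$. The expansion at $0$ shows that here the monomial is $1$. The expansion at $\infty$ then gives $\sum\lambda_b=\sum v(\gamma_b)=|k|$.

Finally, the same terms remain largest for $t'$ near $t$. So $g(t')_b=t'_{w(b)}-v(\gamma_b)$ there. Graded points are dense, and all three parts follow. ∎

## 3. The case of an arbitrary filtration

**Theorem 3.1.** *Equation (1.1) has a solution in split points. For any such solution, $\|\tilde w_i(\mu_i)-\nu_i\|_\infty\le3c$, and $V|_{G_{K_\infty}}$ has a lattice with reduction (1.2).*

**Proposition 3.2.** *Equation (1.1) has a solution in split points.*

*Proof.* Let $\mathbf g$ be the composite of the $f$ maps $t\mapsto g_{i-1}(t)+v(\alpha_i)$. It preserves the sum of the coordinates. A nonexpansive piecewise affine map with finitely many pieces has an invariant half-line [Koh80]. Thus there are $t,\eta$ with
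$$\mathbf g(t+m\eta)=t+(m+1)\eta\qquad(m\ge0).$$

Suppose that $\eta\ne0$. Its least coordinate $\eta_{\min}$ is negative. Let $I$ be the set of indices where it is attained. Let $D_I$ be the subobject spanned by the $e_{i,a}$ with $a\in I$, and let $g_i^I$ be the maps attached to its induced filtration.

Consider a sequence $t^{(m)}$ whose $I$-coordinates converge and whose other coordinates tend to $+\infty$. We claim that $g_i(t^{(m)})$ is again such a sequence, and that
$$\lim g_i(t^{(m)})_I=g_i^I(\lim t^{(m)}_I).$$
The inequality $g_i(t)_I\le g_i^I(t_I)$ holds by definition. So for $b\in I$ the minimizers are bounded, and their components outside $I$ tend to $0$. They may be taken in the finite-dimensional affine space $e_b+W^{>\mu_b}$. We can therefore remove those components by corrections in $W^{>\mu_b}$ tending to $0$. This proves the formula. The other coordinates tend to $+\infty$ because $g_i(t)$ is a permutation of $t$ up to a bounded error.

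Apply the claim $f$ times to $t^{(m)}=t+m\eta-m\eta_{\min}(1,\dots,1)$. By Lemma 2.4(2) for $D_I$,
$$|I|\,\eta_{\min}=t_N(D_I)-t_H(D_I),$$
where the Newton and Hodge numbers are summed over the embeddings. This contradicts weak admissibility.

So $\mathbf g$ has a fixed point, and by Lemma 2.3 it has a rational regular one. The index map of $\mathbf g$ is the composite of those of the $g_i$. Hence each point of the orbit is regular, and therefore split. ∎

Fix a split solution. Rescale the eigenvectors so that $g_i(t_i)=0$, and thus $t_i=v(\alpha_i)$. We drop $i$ when possible.

Let $Y$ be the matrix whose columns are the $Y_b$ of Lemma 2.4. Write $\mathbf e_{ab}$ for the matrix units, and put
$$M=\sum_b\gamma_bu^{-\lambda_b}\mathbf e_{w(b),b},\qquad F=M^{-1}Y.$$
Give the term $q\,u^j\mathbf e_{ab}$ the *degree* $d=j+\mu_a-\mu_b$. Degrees add under multiplication, and positive degrees are at least $N/p$. By construction:

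* at $0$, all terms of $Y-1$ have positive degree;
* at $\infty$, all terms of $F-1$ have negative degree and coefficients in $\mathfrak m$.

Let $v_\xi$ be the Gauss valuation with $v_\xi(u)=\xi$. For matrices put
$$v_\xi(X)=\min_{a,b}\big(v_\xi(X_{ab})+\xi(\mu_a-\mu_b)\big).$$
A term of degree $d$ has valuation $v(q)+\xi d$, and $v_\xi(XX')\ge v_\xi(X)+v_\xi(X')$. On exterior powers we use the weights $\sum_{a\in J}\mu_a$.

The poles of all our rational matrices lie at $0$, at $\infty$, or on the circle $v(u)=1$. So every term in the expansion of such a matrix $X$, at $0$ or at $\infty$, has $v_1\ge v_1(X)$.

**Lemma 3.3.** *Let $r\ge1$. Let $Y'$ be obtained from $Y$, or from $(1-x)^{k_1}Y$, by keeping in each column only the exponents in one chosen class modulo $p^r$. Then $v_1(Y^{-1}Y')\ge-2nr$.*

*Proof.* Put $\Omega=Y^{-1}\theta Y$. The operator $(u-\pi)\theta$ preserves $P$, so $(u-\pi)\Omega$ is a Laurent polynomial. Its terms have positive degree, by the expansion at $0$. Its coefficients are integral, since
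$$\Omega=F^{-1}\theta F-F^{-1}\operatorname{diag}(\lambda)F.$$
Hence $v_1(\Omega)\ge-1$, and by induction $v_1(Y^{-1}\theta^jY)\ge-j$.

Apply Lemma 2.2 to the span of the entries of each column. This gives
$$v_1\Big(Y^{-1}\tbinom\theta hY\Big)\ge-(n-1)(1+\lfloor\log_ph\rfloor).$$
If $\zeta^{p^r}=1$, then $Y(\zeta u)=\sum_h(\zeta-1)^h\binom\theta hY$ and $v(\zeta-1)\ge p^{-r}$. As $p\ge n$, we get
$$v_1\big(Y^{-1}Y(\zeta u)\big)\ge-(n-1)(r+1).$$
A factor $(1-\zeta x)^{k_1}$ does not affect this bound. The class of $j$ is extracted by the average $p^{-r}\sum_\zeta\zeta^{-j}y(\zeta u)$, which costs a further $r$. ∎

Put $\delta_m=\sum_{a\le m}(k_a-t_a)$ and $\beta_m=\sum_{a\le m}(\nu_a-\nu'_a)$.

**Proposition 3.4.** *We have $0\le\delta_m\le S$, $\beta_m\ge0$ and $v_1(Y^{\pm1})\ge-cL$.*

*Proof.* Let $\psi_m(\xi)$ be $v_\xi$ of the first row of $(1-x)^{k_1+\dots+k_m}\bigwedge^mY$, meaning the row indexed by $\{1,\dots,m\}$. This row consists of Laurent polynomials, so $\psi_m$ is concave. It vanishes for large $\xi$, so it is nondecreasing. For $0\le\xi<1$,
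$$\psi_m(\xi)=-\delta_m+\xi\beta_m+v_\xi\big(\text{row }w^{-1}\{1,\dots,m\}\text{ of }\textstyle\bigwedge^mF\big).\tag{3.1}$$
The last term vanishes for small $\xi$. Hence $\beta_m\ge0$ and $-\delta_m\le\psi_m\le0$. Since $\sum_i\delta_{i,m}=S_m$, we get $0\le\delta_m\le S$. In particular, the first row of $\bigwedge^mY$ has $v_1\ge-S$.

The exponents in entry $(a,b)$ of $(1-x)^{k_1}Y$ lie between $\mu_b-\mu_a$ and $k_1+\mu_b-\mu_a$. They are thus smaller than $p^L$ in absolute value. The constant term $T$ of this matrix is upper unitriangular, and Lemma 3.3 gives $v_1(Y^{-1}T)\ge-2nL$. So the first column of $\bigwedge^mY^{-1}$ has $v_1\ge-2n^2L$.

The rows of $Y$ and the columns of $Y^{-1}$ are dual bases. Up to sign, column $b$ of $Y^{-1}$ is therefore the contraction of the first column of $\bigwedge^bY^{-1}$ with the first row of $\bigwedge^{b-1}Y$. Likewise, row $b$ of $Y$ is the contraction of the first row of $\bigwedge^bY$ with the first column of $\bigwedge^{b-1}Y^{-1}$. Thus $v_1(Y^{\pm1})\ge-2n^2L-S\ge-cL$. ∎

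We now use genericity to remove the dependence on $L$.

**Proposition 3.5.** *Put $\beta=\|\nu-\nu'\|_\infty$. Then $\beta\le3c$ and $v_{1/2}(F)+v_{1/2}(F^{-1})\ge-2c$.*

*Proof.* The terms of $M^{\pm1}$ occur in $Y^{\pm1}$ at $\infty$, so $v_1(M^{\pm1})\ge-cL$. This gives $v_1(F^{-1})\ge-2cL$ and $|t_a+\mu_a-\nu'_a|\le cL$. As $|t_a-k_a|\le S$, we obtain $\beta\le2cL$.

Take a term of $F^{-1}$ of degree $-d$, and put $r=\lfloor(d+2\beta)/N\rfloor+1$. If $r>L$, then $d\ge12cL$, and the term has $v_{1/2}\ge d/2-2cL>0$.

Suppose that $r\le L$. Form $Y'$ by keeping the class of $-\lambda_b$ modulo $p^r$ in column $b$. The terms of $M^{-1}Y'-1$ have negative degrees of the form $J+\nu'_a-\nu'_{w(b)}$, with $p^r\mid J$. By genericity, which also gives $p^r\ge2Nr$, these degrees have absolute value at least $Nr-2\beta>d$. So our term also occurs in $Y^{-1}Y'=F^{-1}M^{-1}Y'$. By Lemma 3.3 it has $v_{1/2}\ge d/2-2nr$.

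The two cases together show that
$$v_{1/2}(F^{-1})\ge-C,\qquad C=2n+4n\beta/N.$$
Since $\det F=(1-\pi/u)^{-|k|}$, Jacobi's formula for complementary minors gives $v_{1/2}(\bigwedge^mF)\ge-(n-1)C$. Now (3.1) and $\psi_m(1/2)\le0$ yield
$$\beta\le\max_m\beta_m\le2S+2(n-1)C\le2c+\beta/4.$$
Hence $\beta\le3c$ and $C\le3n$. Finally, $v_{1/2}(F)+v_{1/2}(F^{-1})\ge-nC\ge-2c$. ∎

**Proposition 3.6.** *We have $v_{p/2}(Y-1)\ge6c$.*

*Proof.* It suffices to prove this for $Y^{-1}-1$. Take one of its terms at $0$, of degree $d\ge N/p$, and put $r=\lfloor pd/N\rfloor\ge1$. We claim that the term has $v_1\ge-cr$.

For $r\ge L$ this follows from Proposition 3.4. For $r<L$, form $Y'$ by keeping the exponents divisible by $p^r$. Since $p\mu_i=\nu_{i+1}$ is generic, the terms of $Y'-1$ have degree at least $N(r+1)/p>d$. So our term occurs in $Y^{-1}Y'$, and Lemma 3.3 proves the claim.

The term therefore has
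$$v_{p/2}\ge d\Big(\frac p2-1-\frac p{16}\Big)\ge\frac{3pd}8\ge6c.\qquad∎$$

*Proof of Theorem 3.1.* It remains to construct the lattice. We work over a finite coefficient field containing all the data.

The matrix $Y_i$ is a basis of $\mathcal M_i$ on $1/2\le v(u)\le p/2$. Put $B_i=M_i^{-1}\operatorname{diag}(\alpha_i)$. This monomial matrix has unit coefficients, and its reduction is (1.2). Put $\phi_i(X)=B_iX(u^p)B_i^{-1}$. On the circle $v(u)=1/2$, the Frobenius matrix is
$$A_i=C_i(1+X_i)B_i,\qquad C_i=F_i^{-1},\quad X_i=\phi_i(Y_{i-1}-1).$$

By Proposition 3.5, $\phi_i$ sends a term of degree $d$ for the index $i-1$ to a term of degree at least $pd-6c$ for the index $i$. The valuation of the coefficient is unchanged. Proposition 3.6 therefore gives $v_{1/2}(X_i)\ge3c$. Moreover, $pd-6c\ge d+8c$ for $d\ge N/p$. So $\phi_i$ raises $v_{1/2}$ by at least $4c$ on terms of positive degree.

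Put $Z_i=C_iX_iC_i^{-1}$, so that $v_{1/2}(Z_i)\ge v_{1/2}(X_i)-2c\ge c$. The Banach algebra of matrices on the circle is the orthogonal sum of its subalgebras of positive and of nonpositive degree. Successive approximation gives
$$1+Z_i=(1+Z_i^+)(1+Z_i^-),$$
with $Z_i^\pm$ in these subalgebras and $v_{1/2}(Z_i^\pm)\ge v_{1/2}(Z_i)$.

The matrix $1+Z_i^+$ is invertible on $1/2\le v(u)\le p/2$. Multiply the basis by it. The new Frobenius matrix has the same form, with
$$C_i\ \text{replaced by}\ (1+Z_i^-)C_i,\qquad X_i\ \text{replaced by}\ \phi_i(Z_{i-1}^+).$$
The numbers $v_{1/2}(C_i^{\pm1})$ are unchanged, and $\min_iv_{1/2}(X_i)$ has grown by at least $2c$. So the process converges.

In the limit, $A_i=(1+Z_i^\infty)F_i^{-1}B_i$, where $Z_i^\infty$ has nonpositive degrees and $v_{1/2}(Z_i^\infty)\ge c$. It follows that $v_\xi(Z_i^\infty)\ge c$ for $0\le\xi\le1/2$. Thus the $A_i^{\pm1}$ converge on $0\le v(u)\le1/2$ and are integral, and $\overline A_i=\overline B_i$.

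If $Y_i^\infty$ is the limiting basis, then $\varphi(Y_{i-1}^\infty)A_i^{-1}$ extends it to $1/(2p)\le v(u)\le1/2$. Repeating this extends it to $0<v(u)\le1/2$. Lemma 2.1 finishes the proof. ∎

*Proof of Theorem 1.1.* Compare $p\rho_{i-1}=\tilde w_i(\rho_i)$ with $p\mu_{i-1}=\nu_i$. Theorem 3.1 gives $\|\rho_i-\mu_i\|_\infty\le3c/(p-1)<N/(2p)$. So the $\rho_{0,a}$ are distinct modulo $\mathbb Z$. Now apply Theorem 3.1 and Section 2.1. ∎

*Proof of Corollary 1.3.* Use the bases in the statement. The maps $\mathrm{pr}_z$ are defined over $E_0$, so $\gamma_{i,b}\in E_0^\times$. Equation (1.1) says that
$$g_i(t_i)_b=g_{i-1}(t_{i-1})_{w_i(b)}+v(\alpha_{i,w_i(b)})-v(\gamma_{i,b}).$$
Here $v(\alpha_0)=s$ and $\alpha_i=1$ for $i\neq0$. Sum these equations around the cycle belonging to the constituent. ∎

## 4. The case of a generic filtration

Let $K=\mathbb Q_p$, so that $k_1>\dots>k_n$. We identify vectors with diagonal matrices.

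We first put coordinates on the big cell of the flag variety. For a strictly lower triangular matrix $R$, set
$$R(x)=\sum_{a>b}R_{ab}\,x^{\lceil\mu_b-\mu_a\rceil}\mathbf e_{ab},\qquad\Xi=(1-x)^{-k}\,\frac{R(x)}{1-x}\,(1-x)^k.$$
Let $U$ be the lower unitriangular polynomial solution of $\theta U=U\Xi$ with $U(0)=1$. Let $\mathrm{Fil}_R^j$ be spanned by the columns $b$ of $U(1)$ with $k_b\ge j$.

The entry $U_{ab}(1)$ is a nonzero beta integral times $R_{ab}$, plus a polynomial in entries of $R$ nearer the diagonal. So $R\mapsto\mathrm{Fil}_R$ is a bijection onto the big cell.

Lemma 4.4 defines a nonzero integer polynomial $\mathcal P$, depending only on $n$ and $S$. We call the filtration *generic* if, in some eigenbasis, it is $\mathrm{Fil}_R$ with $R$ integral and $\mathcal P(k,\lfloor\mu\rfloor,R)$ a unit.

**Theorem 4.1.** *Under the hypotheses of Theorem 1.2, write $k-s=y-\mathbf w(y)$ with $y\in\mathcal A$ rational. Then $t=y+s$ is split, with $\tilde w=k+\mathbf w$ and $g(t)=y$.*

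From now on the filtration is $\mathrm{Fil}_R$, with $R$ integral. Put $Y^0=U(1-x)^{-k}$. Then
$$\theta Y^0=Y^0\,\frac{kx+R(x)}{1-x}.\tag{4.1}$$
Integrating from $1$ shows that, for $a>b$, entry $(a,b)$ of $U(1)^{-1}U(x)$ is divisible by $(1-x)^{k_b-k_a}$. So $Y^0$ is a basis of $P$. At $0$, the terms of $Y^0-1$ have positive degree. Hence the $x^jY^0_a$ with $j+\mu_a\ge z$ form a basis of $P^z$.

**Lemma 4.2.** *At $\infty$ we have $Y^0=(-x)^{-k}F^0$, where the terms of $F^0-1$ have negative degree. A term $q\,x^j\mathbf e_{ab}$ of degree $-d$ has $v(q)\ge-n\lfloor d/N\rfloor$.*

*Proof.* We have $F^0=(-x)^kU(-x)^{-k}(1-1/x)^{-k}$. A term $x^j\mathbf e_{ab}$ of $U$ contributes in degrees at most $j+\nu_a-\nu_b$. This quantity is additive, and is negative for every term of $\Xi$.

The matrix $U$ is built from at most $n-1$ multiplications by $\Xi$, each followed by an integration. An integration divides $x^j\mathbf e_{ab}$ by $j$, where $0<j<\nu_b-\nu_a<p^L$. If $j+\nu_a-\nu_b\ge-d$, genericity gives $v(j)\le d/N$. ∎

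Put $S'=S+1$. Let $\tilde w\in k+W_{\rm aff}$ and $\nu'=\tilde w(\mu)$, and suppose that $\|\nu-\nu'\|_\infty<S'$. Define $\mathrm{pr}_z:P^z\to\mathcal H^z$ from $\nu'$, as in Lemma 2.4.

Order the source basis $x^jY_a^0$ by $j+\mu_a$, and the target basis $x^je_a$ by $j+\nu_a$. The matrix of $\mathrm{pr}_z$ is block triangular. The values below $z+S'$ give a square block of size $nS'$. Its entries are, up to sign, coefficients of $F^0$ of degree greater than $-2S'$, and so are integral. The other diagonal block is triangular, with diagonal entries $\pm1$. Let $\Delta_z$ be the determinant of the finite block.

**Proposition 4.3.** *Suppose that every $\Delta_z$ is a unit. Then each rational $t$ in the open alcove containing $\nu'$ is split, with affine map $\tilde w$, and $g(t)=\tilde w^{-1}(t)$.*

*Proof.* Let $Y_b=\mathrm{pr}_{\mu_b}^{-1}(x^{-\lambda_b}e_{w(b)})$. It is an integral combination of the basis vectors of the finite block. Its coefficient on $Y_b^0$ is a unit. Otherwise its reduction would be a nonzero element of the kernel of the reduced block for $z$ just above $\mu_b$.

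Any other term $q\,x^je_a$ of $Y_b$ has $j+\nu'_a=\mu_b-d$ with $d>0$. Lemma 4.2 gives $v(q)\ge-n\lfloor(d+2S')/N\rfloor$. The size of this term, minus that of $x^{-\lambda_b}e_{w(b)}$, is
$$(t_a-t_{w(b)}+j+\lambda_b)-v(q).$$
At $t=\nu'$ the bracket equals $-d$. Throughout the alcove it is therefore negative and less than $1-d$.

If $d+2S'<N$, then $v(q)\ge0$. Otherwise $d\ge N/2$, and $-v(q)\le2nd/N<d-1$. In both cases the difference is negative, so $x^{-\lambda_b}e_{w(b)}$ is the unique largest term of $Y_b$.

As in Lemma 2.4, the $x^jY_b$ give orthogonal bases of the $P^z$. So a unit multiple of $Y_b$ is a minimizer, and $g(t)_b=t_{w(b)}-\lambda_b$. ∎

Put $\eta_a=\lceil z-\nu'_a\rceil-\lceil z-\nu_a\rceil$. Then $|\eta_a|\le S'$ and $\sum\eta_a=0$.

**Lemma 4.4.** *There is a nonzero integer polynomial $\mathcal P$, depending only on $n$ and $S$, with the following property. If $\mathcal P(k,\lfloor\mu\rfloor,R)$ is a unit and all partial sums $\eta_1+\dots+\eta_m$ are nonnegative, then $\Delta_z$ is a unit.*

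*Proof.* We may take $0\le z<1$. Put $l_a=\lceil z-\mu_a\rceil$, $h=k-l$ and $\widehat F=x^{-l}F^0x^l$. Then $\widehat F$ is a lower triangular power series in $1/x$, unipotent at $\infty$. By (4.1), $X=x^{-h}\widehat F$ satisfies
$$\theta X=X\Big(-H+\frac Q{1-x}\Big),\tag{4.2}$$
where $Q=k+R$ and $H=h+\sum\epsilon_{ab}R_{ab}\mathbf e_{ab}$, for certain $\epsilon_{ab}\in\{0,1\}$.

For general lower triangular $H$ and $Q$, with $h$ the diagonal of $H$, equation (4.2) determines $\widehat F$ recursively. One divides only by nonzero integers $j$ and by the numbers $h_a-h_b+j$ with $a\ne b$. Thus $\Delta_z=\pm\Delta_\eta(H,Q)$ for a universal rational function $\Delta_\eta$. Only divisors with $|j|<2S'$ occur in it, and at our values these are units.

Let $\mathcal P$ be the product of the numerators, as polynomials in $(k,\lfloor\mu\rfloor,R)$. The product is over the finitely many choices of $\epsilon$, of $l+\lfloor\mu\rfloor\in\{0,1\}^n$, and of $\eta$ with nonnegative partial sums. We must show that no factor is identically zero.

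The function $\Delta_\eta$ is invariant under conjugation of $(H,Q)$ by lower unitriangular matrices. A general pair can be conjugated, one subdiagonal at a time, to the form prescribed by $\epsilon$. So it suffices to find one complex lower triangular pair, with $h_a-h_b\notin\mathbb Z$ for $a\neq b$, at which $\Delta_\eta\ne0$. This nonvanishing means:
$$\text{no nonzero }q\in\mathbb C[x]^n\text{ has }x^{-\eta}\widehat Fq=O(1/x).\tag{4.3}$$
Equivalently, $x^{-\eta}\widehat FT=1+O(1/x)$ for some $T\in\mathrm{GL}_n(\mathbb C[x])$.

We use induction on $n$, the case $n=1$ being clear. Put $b=\eta_1\ge0$. Take a system on the indices $2,\dots,n$ satisfying (4.3) for $(\eta_1+\eta_2,\eta_3,\dots,\eta_n)$. Multiplying its solution by the corresponding $T$ gives a system (4.2) with a diagonal matrix $h'$ and some matrix $Q'$. Choose $h_1$ general, let $\mathbf e$ be the first unit column, and set
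$$H^*=\begin{pmatrix}h_1&0\\0&h'\end{pmatrix},\qquad Q^*=\begin{pmatrix}\kappa&0\\ \kappa\mathbf e&Q'\end{pmatrix}.$$

Let $x^{-H^*}F^*$ be the solution with $F^*(\infty)=1$, and put $\sigma=h_1-h'_2$. As $\kappa\to\infty$, the recursion shows that, coefficientwise,
$$F^*(\kappa x)\longrightarrow\begin{pmatrix}e^{1/x}&0\\ \Phi\,\mathbf e&1\end{pmatrix},\qquad\Phi=\sum_{j\ge1}\Phi_jx^{-j},\quad\Phi_j=\frac1{(1-\sigma)\cdots(j-\sigma)}.$$
For this limit and the vector $(b,-b,0,\dots,0)$, condition (4.3) says that the matrix $(\Phi_{i+j})_{1\le i\le b,\ 0\le j<b}$ is invertible. It is, because $\Phi_{i+j}/\Phi_{i+b-1}$ is a monic polynomial in $i$ of degree $b-1-j$. Hence $F^*$ satisfies the same condition for large $\kappa$.

Now multiply the solution on the right by $\operatorname{diag}(1,T^{-1})$, which makes the system lower triangular. Then multiply by a matrix $\left(\begin{smallmatrix}1&0\\q&1\end{smallmatrix}\right)$, with $q$ polynomial, to remove the positive powers of $x$ at $\infty$ from the first column of the system. This is possible because $h_1$ is general. The result is a lower triangular pair satisfying (4.3) for $\eta$. ∎

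*Proof of Theorem 4.1.* Put $\tilde w=k+\mathbf w$, with linear part $w$. Then $t=\tilde w(y)$ lies in the alcove of $\nu'=\tilde w(\mu)$, and
$$\nu-\nu'=(k-s)+(1-w)(\mu-y).$$
Since $\mu,y\in\mathcal A$, the entries of the last vector lie in $(-1,1)$. So $\|\nu-\nu'\|_\infty<S'$.

For every $z$, the vector $\eta-(k-s)$ has sum $0$ and entries in $(-2,2)$. Hence, for $0<m<n$,
$$\eta_1+\dots+\eta_m>S_m-2\min(m,n-m)\ge-1.$$
These partial sums are integers, so they are nonnegative. Lemma 4.4 and Proposition 4.3 now apply. ∎

Since $t=g(t)+s$, Theorem 1.2 follows from Theorem 1.1.

**Remark 4.5.** Generic filtrations are plentiful. As $k_a$ runs through the classes modulo $p(p-1)$, the pairs $(k_a,\lfloor\mu_a\rfloor)$ modulo $p$ are distinct. So $\mathcal P(k,\lfloor\mu\rfloor,\cdot)$ is nonzero modulo $p$ for all but a proportion $O_{n,S}(1/p)$ of weights.

The proof of Theorem 4.1 does not use weak admissibility, and in fact implies it. Indeed, summing $t_I-s_I=g(t)_I\le g^I(t_I)$ gives $t_H(D_I)\le t_N(D_I)$. Hence every such $R$ and $s$ occurs for some $V$.

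## 5. Examples

### 5.1. Dimension two

Here $g$ can be written down for every $K$. Twist so that each $k_i$ has the form $(\kappa,0)$, and put $m=\lfloor\mu_1\rfloor$. If $\mathrm{Fil}^\kappa=\langle e_2\rangle$, then $g(t)=(t_1,t_2-\kappa)$.

Otherwise let $\mathrm{Fil}^\kappa=\langle e_1+qe_2\rangle$. The elements $(y_1,y_2)$ of $(1-x)^\kappa P$ are cut out by the equations
$$\sum_jj^d\pi^j(y_{2,j}-qy_{1,j})=0\qquad(0\le d<\kappa).$$
At a split point, the largest minor of these equations uses an initial interval of exponents in each coordinate. With $\mathrm{Vand}$ the Vandermonde determinant, put
$$b_m(\tau)=\min_{0\le j\le\kappa}\Big\{j(\tau+j-\kappa-m)+v\big(\mathrm{Vand}(0,\dots,j-1,\ m,\dots,m+\kappa-j-1)\big)\Big\}.$$
Comparing these minors for $P^0$ and $P^{>0}$ gives
$$g(t)=(t_1-\kappa-Z,\ t_2+Z),\qquad Z=(b_{m+1}-b_m)\big(t_1-t_2+v(q)\big).$$

Now take $V=V_{\kappa+1,a_p}$, so that (1.1) reads $Z=-v(a_p)$. At a split solution, the minimum defining $b_m$ is attained at some $j\le3c$, and the one defining $b_{m+1}$ at $j$ or $j+1$. The Vandermonde determinants for the index $j$ have ratio $\binom{\kappa+m-j}j/\binom mj$, and the numerator is a unit by genericity. Put $\ell_j=j+v\binom mj$. The two possibilities are as follows.

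* If both minima are at $j$, then $v(a_p)=\ell_j$ and $\gamma_2=p^j\binom mj/\binom{\kappa+m-j}j$. So
$$\overline V^{ss}\cong\mathrm{unr}(y)\,\omega^{\kappa-j}\oplus\mathrm{unr}(y^{-1})\,\omega^j,\qquad y=\overline{a_p/\gamma_2},$$
where $\mathrm{unr}(y)$ sends geometric Frobenius to $y$.
* Otherwise $\ell_j<v(a_p)<\ell_{j+1}$, and on inertia $\overline V^{ss}\cong\mathrm{ind}\,\omega_2^{\kappa+(p-1)(j-m)}$.

For $v(a_p)=2$, this gives the four lines of the case $5\le a\le p-1$ of [GM26, Theorem 1.1], including both unramified constants, whenever the weight is $N$-generic.

### 5.2. Table in dimension three

Let $n=3$ in Theorem 1.2. Let $h_j\in[0,p-2]$ be the residue of $k_j$ modulo $p-1$, and put $z_j=s_j-k_j+h_j$. With $y$ as in Theorem 4.1, put $y'=y-\lfloor\mu\rfloor$ and $\rho'=\rho-\lfloor\mu\rfloor$. Then
$$p\rho'_j-\rho'_{w^{-1}(j)}=z_j+y'_j-y'_{w^{-1}(j)}\in\mathbb Z.$$
So $z_j$ is an integer exactly when $w(j)=j$. Otherwise it is rounded up if $h_j>h_{w^{-1}(j)}$, and down if not. Relabel the indices so that $h_1>h_2>h_3$.

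| Slopes | $\overline V^{ss}$ on inertia |
|---|---|
| all $z_j\in\mathbb Z$ | $\omega^{z_1}\oplus\omega^{z_2}\oplus\omega^{z_3}$ |
| only $z_j\in\mathbb Z$; the other indices are $a<b$ | $\omega^{z_j}\oplus\mathrm{ind}\,\omega_2^{\lceil z_a\rceil+p\lfloor z_b\rfloor}$ |
| no $z_j\in\mathbb Z$; fractional parts sum to $1$ | $\mathrm{ind}\,\omega_3^{\lceil z_1\rceil+p\lfloor z_2\rfloor+p^2\lfloor z_3\rfloor}$ |
| no $z_j\in\mathbb Z$; fractional parts sum to $2$ | $\mathrm{ind}\,\omega_3^{\lceil z_1\rceil+p\lfloor z_3\rfloor+p^2\lceil z_2\rceil}$ |
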